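\documentclass{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\BR{\mathbb{R}}
\newcommand\BC{\mathbb{C}}
\newcommand\BB{\mathbb{B}}
\newcommand\BD{\mathbb{D}}
\newcommand\BE{\mathbb{E}}
\newcommand\BP{\mathbb{P}}
\newcommand\cA{\mathcal{A}}
\newcommand\cB{\mathcal{B}}
\newcommand\cF{\mathcal{F}}
\newcommand\cT{\mathcal{T}}
\newcommand\e{\mathrm{e}}
\newcommand\wrt{\,\mathrm{d}}
\newcommand\Var{\operatorname{Var}}
\newcommand\Lip{\operatorname{Lip}}
\newcommand\dist{\operatorname{dist}}

\begin{document}

\title[$BMO$ for convex bodies of high dimension]
{$BMO$ and the John--Nirenberg inequality\\ for convex bodies of high dimension}
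\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose that $K$ is a convex body in $\BR^n$, and consider the functions of
bounded mean oscillation over the homothets of $K$. The resulting space does
not depend on $K$, but its seminorm does, and the classical theory produces
constants which grow exponentially with $n$. We show that the true order of
growth in the worst case is $n^{1/3}$. The seminorms associated to any two
isotropic bodies differ by a factor at most $Cn^{1/3}$, and this order is
attained by the cube and the Euclidean ball. Moreover, the John--Nirenberg
inequality holds for every $K$ with constant at most
$Cn^{1/3}(\log n)^{-2/3}$, while for the polydisc the constant is at least
$cn^{1/3}(\log n)^{-5/6}$. In the proofs an isoperimetric inequality takes
the place of the doubling property.
\end{abstract}

\maketitle

\section{Introduction}

Suppose that $K$ is a convex body in $\BR^n$, where $n\geq2$, and denote by
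$\cB_K$ the family of its homothets $x+rK$, with $x$ in $\BR^n$ and $r>0$.
For a real valued locally integrable function $f$ set
$$
\|f\|_K=\sup_{B\in\cB_K}\frac1{|B|}\int_B|f-f_B|\wrt x,
$$
where $f_B$ is the mean of $f$ on $B$. The cube and the Euclidean ball give
the two usual seminorms on $BMO(\BR^n)$. If $K$ is symmetric, then $\cB_K$ is
the family of balls of a normed space. Denote by $J(K)$ the least constant $J$
such that
\begin{equation}\label{f: J}
\frac1{|B|}\int_B\e^{|f-f_B|/J}\wrt x\leq2
\qquad\text{whenever $B\in\cB_K$ and $\|f\|_K\leq1$}.
\end{equation}
Two basic facts are that all the seminorms $\|\cdot\|_K$ are equivalent, and
that $J(K)$ is finite; the latter is the theorem of F.~John and L.~Nirenberg
\cite{JN}. The standard proofs compare the measure of a set with that of a
dilate, and so they lose factors which are at least exponential in $n$.

How the constants really depend on the dimension is an old problem.
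I.~Wik \cite{W} used the product structure of the cube to prove that
$J(K)\leq C\sqrt n$ in that case. M.~Cwikel, Y.~Sagher and P.~Shvartsman
\cite{CSS,Cw} asked whether the constants for cubes are dimension free, and
set up the problem for general families of sets; see also the work of
G.~Dafni and R.~Gibara \cite{DG} on bases of shapes. For Euclidean balls and
the quadratic seminorm, L.~Slavin and P.~Zatitskii \cite{SZ} obtained
exponential decay of the distribution function at the rate $c/\sqrt n$, with a
prefactor depending on $n$. For a general convex body we know of no
subexponential bound in the literature.

In this paper we determine the worst possible power of $n$ in both problems.
We prove that if $K$ and $L$ are isotropic convex bodies and $\|f\|_K\leq1$,
then
\begin{equation}\label{f: main}
\bigl|\{x\in B:|f(x)-f_B|>t\}\bigr|
\leq C\exp\Bigl(-c\min\Bigl(\frac{t^3}n,\frac t{\log n}\Bigr)\Bigr)\,|B|
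\end{equation}
for all $B$ in $\cB_L$ and all $t>0$ (Theorem~\ref{t: JN}). Here and below
$c$ and $C$ are positive absolute constants. In particular
$$
\|f\|_L\leq C\,n^{1/3}\,\|f\|_K .
$$
This is sharp already in the most classical case: \emph{the best constant in
the estimate of the mean oscillation over cubes by the mean oscillation over
Euclidean balls lies between $cn^{1/3}$ and $Cn^{1/3}$}. For a single body we
obtain
\begin{equation}\label{f: supJ}
c\,\frac{n^{1/3}}{(\log n)^{5/6}}
\leq\sup_{K\subset\BR^n}J(K)
\leq C\,\frac{n^{1/3}}{(\log n)^{2/3}}
\end{equation}
(Corollary~\ref{c: JN} and Theorem~\ref{t: examples}). Thus every convex body
satisfies a bound better than that of \cite{W}, and yet there are normed spaces
in which a power of the dimension must be lost. We do not determine the exact
power of the logarithm in \eqref{f: supJ}, nor the order of $J(K)$ for the
cube or the ball.

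The idea from which we start is due to A.~Carbonaro, G.~Mauceri and S.~Meda
\cite{CMM}. Building on work of A.D.~Ionescu \cite{I}, they showed that on
certain nondoubling spaces an isoperimetric inequality yields a relative
distributional inequality, in the sense of D.L.~Burkholder and R.F.~Gundy
\cite{BG}. The doubling constant $2^n$ of Lebesgue measure is useless for our
purposes, whereas convex bodies satisfy an isoperimetric inequality which is
uniform in $n$. In the classical stopping time argument, doubling bounds the
amount by which an average overshoots the stopping level. In
Section~\ref{s: JN} we bound the overshoot by isoperimetry.

As in \cite{SZ}, where the heat kernel is used, we first pass to a smooth kernel
which carries a martingale. Ours is an infinite convolution of dilates of $K$;
in Section~\ref{s: averages} we show that the corresponding average of $f$ at
scale $r$ has Lipschitz constant at most $C/r$. An estimate for the volume of
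the parallel sets of $L$, proved in Section~\ref{s: prelim}, then implies that
$f$ is within about $\sqrt{nr}$ of this average on most of $L$. The two
quantities balance at $r=n^{-1/3}$. The examples in Section~\ref{s: examples}
show that both losses can occur together.

\section{Geometric assumptions}\label{s: geom}

We denote by $\BB$ the Euclidean unit ball, by $\Lip F$ the Euclidean Lipschitz
constant of $F$, and by $\mu_K$ the uniform probability measure on $K$.
The body $K$ is \emph{isotropic} if $\mu_K$ has barycentre $0$ and its
covariance matrix is the identity. Every convex body has an isotropic affine
image, and $J(K)$ is an affine invariant. Cubes and Euclidean balls have
isotropic homothets, which define the same seminorms.

In Sections~\ref{s: prelim}--\ref{s: JN} the bodies $K$ and $L$ are assumed to
be isotropic. We use three known properties of an isotropic body $K$.
\begin{enumerate}
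\item[(i)] \emph{Inclusions}: $\BB\subset K\subset(n+1)\BB$
\cite[Thm~4.1]{KLS}.
\item[(ii)] \emph{Isoperimetric property} (I): the boundary measure with respect
to $\mu_K$ of a set $E$ is at least $c\,\mu_K(E)$ whenever $\mu_K(E)\leq1/2$.
By the inequalities of Cheeger and Buser--Ledoux (see \cite[Section~1]{K}),
this is equivalent to the existence of an absolute constant $P\geq1$ such that
\begin{equation}\label{f: P}
\Var_{\mu_K}\phi\leq P\int|\nabla\phi|^2\wrt\mu_K
\qquad\forall\phi\in W^{1,2}(K).
\end{equation}
We shall use it in this form. It was conjectured in \cite{KLS} and has recently
been proved; see \cite{BKL} and \cite{BK}.
\item[(iii)] \emph{Slicing property} (S): the image of $\mu_K$ under the
orthogonal projection onto any subspace of dimension $j$ has density at most
$C^j$. Since this image is isotropic and log-concave, (S) is a standard form of
the slicing theorem of B.~Klartag and J.~Lehec \cite{KL}.
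\end{enumerate}

\begin{remark}
Property (S) is needed only in Proposition~\ref{p: parallel}. The constants in
Sections~\ref{s: prelim}--\ref{s: JN} depend at most polynomially on $P$. Hence
the earlier bound $P\leq C\log n$ of \cite{K} already gives our upper estimates
up to powers of $\log n$. For the cube and the ball \eqref{f: P} is classical.
\end{remark}

We call a function \emph{regular} if it is smooth and is bounded together with
each of its derivatives. We also record a consequence of Jensen's inequality.
If $p\geq1$ and the law of a random element $\xi$ is at most $\e^p$ times that
of $\xi'$, then for every nonnegative function $\Phi$
\begin{equation}\label{f: Jensen}
\BE\,\e^{\Phi(\xi')}\leq2\quad\Longrightarrow\quad\BE\,\Phi(\xi)\leq2p.
\end{equation}

\section{Preliminary results}\label{s: prelim}

Our first proposition collects consequences of property (I). Part (i) plays the
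role of \cite[Prop.~3.1]{CMM}, part (ii) goes back to M.~Gromov and V.D.~Milman
\cite{GM}, and part (iii) is the construction of Stein kernels of T.~Courtade,
M.~Fathi and A.~Pananjady \cite{CFP}.

\begin{proposition}\label{p: I}
Suppose that $Y$ has law $\mu_K$ and that $\Lip H\leq\ell$. Then:
\begin{enumerate}
\item[(i)] if $\mu_K(H>t)\leq1/2$ and $s>0$, then
$\mu_K(H>t+s)\leq2P\ell^2s^{-2}\,\mu_K(H>t)$;
\item[(ii)] $\BE\exp\bigl(|H(Y)-H_K|/(C\ell)\bigr)\leq2$;
\item[(iii)] there is a linear map $v\mapsto u_v$ from $\BR^n$ to $W^{1,2}(K)$
such that $\BE\nabla u_v(Y)=v$, $\BE|\nabla u_v(Y)|^2\leq P|v|^2$ and
$$
\BE\bigl[\phi(Y)\langle Y,v\rangle\bigr]
=\BE\langle\nabla\phi(Y),\nabla u_v(Y)\rangle
\qquad\forall\phi\in W^{1,2}(K).
$$
\end{enumerate}
\end{proposition}

\begin{proof}
To prove (i), set $\phi=\min((H-t)_+,s)$. This function vanishes on a set of
measure at least $1/2$, so that $(\BE\phi)^2\leq\BE\phi^2/2$. Therefore
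$$
s^2\mu_K(H>t+s)\leq\BE\phi^2\leq2\Var\phi\leq2P\ell^2\mu_K(H>t).
$$
For (ii), iterate (i) with $s=2\sqrt P\ell$, for $H$ and for $-H$, starting from
a median. A median differs from the mean by at most $\sqrt{2P}\ell$.

As for (iii), give the functions of mean zero in $W^{1,2}(K)$ the inner product
$\BE\langle\nabla\phi,\nabla\psi\rangle$. By \eqref{f: P} the functional
$\phi\mapsto\BE[\phi(Y)\langle Y,v\rangle]$ has norm at most $\sqrt P|v|$ on this
Hilbert space. Let $u_v$ represent it. The identity extends to constants because
$\BE Y=0$, and for linear $\phi$ it gives $\BE\nabla u_v(Y)=v$.
\end{proof}

The inclusion $\BB\subset L$ implies that $|L+t\BB|\leq\e^{nt}|L|$. The next
result improves the exponent, and is the source of the power $n^{1/3}$.

\begin{proposition}\label{p: parallel}
For every $t>0$
$$
|L+t\BB|\leq C\exp\bigl(C(nt)^{2/3}\bigr)\,|L|.
$$
\end{proposition}

\begin{proof}
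By approximation we may assume that $L$ is an isotropic polytope. Write
$L_t=L+t\BB$ and $U=\dist(\cdot,L)^2/2$. For $z$ in $\BR^n$ consider the face of
$L$ whose relative interior contains the point of $L$ nearest to $z$. Denote by
$\kappa(z)$ its codimension and by $\Pi(z)$ the orthogonal projection onto its
normal space. The points $z$ which correspond to a given face form a convex cell,
the orthogonal sum of the relative interior of the face and of its normal cone.
The function $U$ is convex and $C^1$, and on each cell it agrees with a quadratic
polynomial with Hessian $\Pi$. As in Steiner's formula, there are numbers
$a_j\geq0$ such that
\begin{equation}\label{f: Steiner}
\bigl|\{z\in L_t:\kappa(z)=j\}\bigr|=a_jt^j
\qquad\forall t>0\quad\forall j\in\{0,\dots,n\}.
\end{equation}

Fix $t$, and let $k$ be an index at which $a_j(t/2)^j$ is largest. We claim that
\begin{equation}\label{f: claim}
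k\leq C\bigl(1+(nt)^{2/3}\bigr).
\end{equation}
We may suppose that $k\geq10$. Let $X$ and $Z$ be independent and uniformly
distributed in $L$ and $L_t$ respectively. By the choice of $k$ we have
$\BP(\kappa(Z)=j)\leq a_jt^j/(a_kt^k)\leq2^{j-k}$, whence
\begin{equation}\label{f: codim}
\BP\bigl(\kappa(Z)\leq k/2\bigr)\leq2^{1-k/2}.
\end{equation}
By \eqref{f: Steiner}, the conditional mean of $t^2/2-U(Z)$ given $\kappa(Z)=j$
is $t^2/(j+2)$. The vector field $(t^2/2-U(z))\,z$ vanishes on the boundary of
$L_t$, so the divergence theorem and \eqref{f: codim} give
$$
\BE\langle\nabla U(Z),Z\rangle=n\,\BE\bigl[t^2/2-U(Z)\bigr]\leq Cnt^2/k.
$$
Set $Z_u=(1-u)Z+uX$ and $q(u)=U(Z_u)$. Then $q$ is $C^1$ and piecewise
quadratic, $q'(1)=0$, and $q'(0)=\langle\nabla U(Z),X-Z\rangle$. Since $\BE X=0$,
\begin{equation}\label{f: above}
\int_0^1\BE\,q''(u)\wrt u\leq Cnt^2/k.
\end{equation}

On the other hand, for all but finitely many $u$ in $(0,1)$,
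$$
q''(u)=|\Pi(Z_u)(X-Z)|^2\geq|\Pi(Z_u)(X-Z_u)|^2 .
$$
If $j>k/2$, then a ball of radius $\sqrt{\varepsilon k}$ in $\BR^j$ has volume at
most $(C\varepsilon)^{j/2}$. Condition on $Z$, and use (S) and \eqref{f: codim}.
For a sufficiently small absolute constant $\varepsilon$ we obtain
$$
\BP\bigl(|\Pi(Z)(X-Z)|^2\leq\varepsilon k\bigr)\leq3\cdot2^{-k/2}.
$$
Given $X$, the point $Z_u$ is uniformly distributed in a subset of $L_t$ of
measure $(1-u)^n|L_t|$. Hence the law of $(X,Z_u)$ is at most $(1-u)^{-n}$ times
that of $(X,Z)$. If $u\leq k/(8n)$, this factor is at most $\e^{k/7}$, and
$3\cdot2^{-k/2}\e^{k/7}\leq1/2$. Thus $\BE\,q''(u)\geq\varepsilon k/2$ for almost
all such $u$. Comparison with \eqref{f: above} yields $k^3\leq Cn^2t^2$, which
proves \eqref{f: claim}.

Now set $b(t)=\max_ja_jt^j$. If $t\leq1/n$, then $b(t)\leq|L_t|\leq\e|L|$.
If $t>1/n$, then \eqref{f: claim}, with $2t$ in place of $t$, shows that
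$b(t)\leq\exp(C(nt)^{2/3})\,b(t/2)$. By iteration
$b(t)\leq\e\exp(C(nt)^{2/3})|L|$ for every $t$. Finally,
$|L_t|=\sum_j2^{-j}a_j(2t)^j\leq2\,b(2t)$.
\end{proof}

A random displacement $sY$ has length about $s\sqrt n$. The following lemma shows
that, for small $s$, it moves the uniform measure on a large subset of $L$ by much
less.

\begin{lemma}\label{l: displacement}
Suppose that $p\geq1$, that $X$ is uniformly distributed in a subset $\Omega$ of
$L$ with $|\Omega|\geq\e^{-p}|L|$, and that $Y$ has law $\mu_K$ and is independent
of $X$. Then for every regular function $F$ and every $s>0$
$$
|\BE F(X+sY)-\BE F(X)|\leq Cs\sqrt{p+ns}\;\Lip F.
$$
\end{lemma}

\begin{proof}
Let $G$ be a standard Gaussian vector independent of $(X,Y)$. Set $Z=X+sG$ and
$\eta(Z)=\BE[G\,|\,Z]$. We claim that
\begin{equation}\label{f: eta}
\BE|\eta(Z)|^2\leq C(p+ns).
\end{equation}
Define $V=\dist(\cdot,L)^2/(4s^2)$, and define $w$ by $\int\e^{-V}=\e^w|L|$.
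We have
$$
\int\e^{-V}=\int_0^\infty\e^{-u}\,|L+2s\sqrt u\,\BB|\wrt u .
$$
Since $C(ns)^{2/3}u^{1/3}\leq u/2+C'ns$, Proposition~\ref{p: parallel} gives
$w\leq C(1+ns)$. The density of $Z$ at $z$ is $\BP(z-sG\in\Omega)/|\Omega|$.
By the Gaussian tail bound for a half-space containing $L$, it is at most
$\e^{p-2V(z)}/|L|$. Hence $\BE\,\e^{V(Z)}\leq\e^{p+w}$, and
$\BE V(Z)\leq p+w$. Furthermore, the conditional density of $Z$ given $G$ is at
most $\e^p/|L|$, so that
$$
\BE\exp\Bigl(\langle\eta(Z),G\rangle-\frac{|\eta(Z)|^2}2-V(Z)\Bigr)
\leq\frac{\e^p}{|L|}\int\e^{-V(z)}\,
\BE\,\e^{\langle\eta(z),G\rangle-|\eta(z)|^2/2}\wrt z=\e^{p+w}.
$$
By Jensen's inequality $\BE|\eta(Z)|^2/2\leq\BE V(Z)+p+w$, and \eqref{f: eta}
follows.

The derivative of $\BE F(X+\sigma G)$ in $\sigma$ is
$\BE\langle\nabla F(X+\sigma G),G\rangle$. Condition on $X+\sigma G$, apply
\eqref{f: eta} with $\sigma$ in place of $s$, and integrate over $(0,s)$. We obtain
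\begin{equation}\label{f: Gauss}
|\BE F(Z)-\BE F(X)|\leq Cs\sqrt{p+ns}\;\Lip F.
\end{equation}
Applied to the translates of $F$, this gives the same bound for
$|\BE F(Z+sY)-\BE F(X+sY)|$.

It remains to compare $Z+sY$ with $Z$. We use Proposition~\ref{p: I}~(iii), and
then Gaussian integration by parts in the form
$\BE\,\partial_i\phi(Z)=s^{-1}\BE[\phi(Z)\eta_i(Z)]$:
\begin{align*}
\frac{\mathrm d}{\mathrm d\sigma}\BE F(Z+\sigma Y)
&=\sum_i\BE\bigl[\partial_iF(Z+\sigma Y)\,\langle Y,e_i\rangle\bigr]\\
&=\sigma\sum_{i,j}\BE\bigl[\partial_i\partial_jF(Z+\sigma Y)\,
\partial_ju_{e_i}(Y)\bigr]\\
&=\frac\sigma s\,\BE\bigl\langle\nabla F(Z+\sigma Y),
\nabla u_{\eta(Z)}(Y)\bigr\rangle .
\end{align*}
As $Y$ and $Z$ are independent, for $\sigma\leq s$ this is at most
$(P\,\BE|\eta(Z)|^2)^{1/2}\Lip F$ in absolute value. Integration over $(0,s)$ and
\eqref{f: eta} complete the proof.
\end{proof}

\section{Estimates for averaging operators}\label{s: averages}

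Let $Y,Y_0,Y_1,\dots$ be independent vectors with law $\mu_K$. Set
$$
\theta=\Bigl(1-\frac1{4P}\Bigr)^{1/2}
\qquad\text{and}\qquad
S=\sum_{k=0}^\infty\theta^kY_k,
$$
and for $r>0$ define
$$
\cA_rf(x)=\BE f(x+rY)\qquad\text{and}\qquad\cT_rf(x)=\BE f(x+rS).
$$
These operators commute, preserve regularity, and increase neither
$\|\cdot\|_K$ nor the Lipschitz constant. Moreover $\cT_r=\cA_r\cT_{\theta r}$.

\begin{lemma}\label{l: contraction}
For every Lipschitz function $F$ and every $r>0$
$$
\Lip\cA_rF\leq\theta^2\Lip F+12\,\|F\|_K/r .
$$
\end{lemma}

\begin{proof}
By translation and dilation it suffices to estimate the derivative of $\cA_1F$ at
$0$ in the direction of a unit vector $v$. Write $\zeta=\langle Y,v\rangle$.
By Proposition~\ref{p: I}~(iii) this derivative is
$$
\BE\langle\nabla F(Y),v\rangle
=\BE\bigl\langle\nabla F(Y),v-P^{-1}\nabla u_v(Y)\bigr\rangle
+P^{-1}\,\BE\bigl[(F(Y)-F_K)\,\zeta\bigr].
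$$
Since $\BE|v-P^{-1}\nabla u_v(Y)|^2\leq1-2/P+1/P$, the first summand is at most
$(1-1/(2P))\Lip F$. By \eqref{f: P} we have $\BE\zeta^4\leq1+4P\leq5P$, and hence
$\BE[|F(Y)-F_K|\,\zeta^2]\leq3P\Lip F$. As $|\zeta|\leq12P+\zeta^2/(12P)$, the
second summand is at most $12\|F\|_K+(4P)^{-1}\Lip F$.
\end{proof}

\begin{proposition}\label{p: T}
Suppose that $f$ is regular and $\|f\|_K\leq1$. Then for all $r>0$ and $x$ in
$\BR^n$:
\begin{enumerate}
\item[(i)] $\Lip\cT_rf\leq C/r$;
\item[(ii)] $\BE|f(x+rS)-\cT_rf(x)|\leq C\log n$.
\end{enumerate}
\end{proposition}

\begin{proof}
We begin with (i). Set $\lambda(r)=r\Lip\cT_rf$. Lemma~\ref{l: contraction} gives
$\lambda(r)\leq\theta\lambda(\theta r)+12$. Since $\lambda(r)\leq r\Lip f$,
iteration yields $\lambda(r)\leq12/(1-\theta)$.

In the proof of (ii) we may take $x=0$ and $r=1$. Define $f_0=f$,
$f_{k+1}=\cA_{\theta^k}f_k$ and $S_k=\sum_{i\geq k}\theta^iY_i$. Conditioning on
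$S_{k+1}$, we see that
$\BE|f_k(S_k)-f_{k+1}(S_{k+1})|\leq\|f_k\|_K\leq1$. Thus for every $m$
\begin{equation}\label{f: m steps}
\BE|f(S)-f_{m+1}(S_{m+1})|\leq m+1.
\end{equation}

If $|v|\leq1/(2n)$, then $K\cap(K+v)$ contains $(1-|v|)K$, because $\BB\subset K$.
So its measure is at least $|K|/2$, and $|f_1(y)-f_1(y+v)|\leq4$ for every $y$.
Consequently $|f_1(y)-f_1(z)|\leq4+8n|y-z|$ for all $y$ and $z$. The function
$$
F(y)=\inf_z\bigl(f_1(z)+8n|y-z|\bigr)
$$
therefore satisfies $\Lip F\leq8n$, $f_1-4\leq F\leq f_1$ and $\|F\|_K\leq5$.
Set $H=\cA_\theta\cdots\cA_{\theta^m}F$. Then $|H-f_{m+1}|\leq4$. We apply
Lemma~\ref{l: contraction} $m$ times, starting with the smallest radius, and get
$$
\Lip H\leq8n\,\theta^{2m}+60\sum_{k=1}^m\theta^{2(k-1)}\theta^{-k}.
$$
This is at most $C$ for a suitable $m\leq C\log n$. By \eqref{f: P}, applied to
each independent summand of $S_{m+1}$ in turn,
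$\Var H(S_{m+1})\leq P(\Lip H)^2\sum_k\theta^{2k}\leq C$.
Together with \eqref{f: m steps}, this shows that $f(S)$ is within $C\log n$ of a
constant in $L^1$, and (ii) follows.
\end{proof}

\section{A relative distributional inequality and the John--Nirenberg
inequality}\label{s: JN}

Suppose that $f$ is regular and $\|f\|_K\leq1$, and fix $x$ and $r$. Denote by
$\cF_k$ the $\sigma$-algebra generated by $Y_0,\dots,Y_{k-1}$, and set
$$
M_k=\cT_{\theta^kr}f\Bigl(x+r\sum_{i<k}\theta^iY_i\Bigr)-\cT_rf(x)
\qquad\text{and}\qquad M^*=\sup_kM_k .
$$
Then $(M_k)$ is a bounded martingale, $M_0=0$, and
$M_\infty=f(x+rS)-\cT_rf(x)$. We have no dimension free pointwise bound for its
increments. Property (I) provides the substitute: a step which crosses a level
is unlikely to go far beyond it, \emph{relative to the probability of crossing}.

\begin{lemma}\label{l: rdi}
There is an absolute constant $C$ such that
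$$
\BP(M^*>\alpha+C\log n)\leq\tfrac12\,\BP(M^*>\alpha)\qquad\forall\alpha\geq0 .
$$
Consequently, for a larger absolute constant $C$,
\begin{equation}\label{f: smooth JN}
\BE\exp\Bigl(\frac{|f(x+rS)-\cT_rf(x)|}{C\log n}\Bigr)\leq2 .
\end{equation}
\end{lemma}

\begin{proof}
Denote by $\tau$ the first $k$ such that $M_k>\alpha$, so that
$\{\tau<\infty\}=\{M^*>\alpha\}$ and $\tau\geq1$. Given $\cF_k$, the variable
$M_{k+1}$ is a function of $Y_k$ with mean $M_k$. By Proposition~\ref{p: T}~(i)
its Lipschitz constant is at most an absolute constant $\ell$. Set
$b=\sqrt{2P}\ell$.

On $\{\tau>k\}$ we have $M_k\leq\alpha$, whence
$\BP(M_{k+1}>\alpha+b\,|\,\cF_k)\leq1/2$ by \eqref{f: P} and Chebyshev's inequality.
On this set Proposition~\ref{p: I}~(i), with $s=2b$, gives
$$
\BP(M_{k+1}>\alpha+3b\,|\,\cF_k)
\leq\tfrac14\,\BP(M_{k+1}>\alpha+b\,|\,\cF_k)
\leq\tfrac14\,\BP(\tau=k+1\,|\,\cF_k).
$$
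We integrate over $\{\tau>k\}$ and sum over $k$, and obtain
$$
\BP(\tau<\infty,\ M_\tau>\alpha+3b)\leq\tfrac14\,\BP(\tau<\infty).
$$
By Proposition~\ref{p: T}~(ii) we have
$\BE[\,|M_\infty-M_k|\,|\,\cF_k]\leq\beta$, where $\beta=C\log n$.
Doob's inequality, applied conditionally on each of the sets $\{\tau=k\}$, gives
$$
\BP\Bigl(\tau<\infty,\ \sup_{i\geq\tau}|M_i-M_\tau|>4\beta\Bigr)
\leq\tfrac14\,\BP(\tau<\infty).
$$
If $M^*>\alpha+3b+4\beta$, then one of these two events occurs. This proves the
first assertion. Its iteration, for $f$ and for $-f$, gives \eqref{f: smooth JN}.
\end{proof}

\begin{theorem}\label{t: JN}
Suppose that $K$ and $L$ are isotropic convex bodies in $\BR^n$, that
$\|f\|_K\leq1$ and that $B$ is in $\cB_L$. Then:
\begin{enumerate}
\item[(i)] if $p\geq1$ and $\Omega$ is a subset of $B$ with
$|\Omega|\geq\e^{-p}|B|$, then
$$
|f_\Omega-f_B|\leq C\bigl((np)^{1/3}+p\log n\bigr);
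$$
\item[(ii)] inequality \eqref{f: main} holds for every $t>0$.
\end{enumerate}
\end{theorem}

\begin{proof}
We begin with (i). We may assume that $B=L$. Truncation at most doubles
$\|f\|_K$, mollification does not increase it, and the conclusion passes to
limits in $L^1(L)$. Hence we may also assume that $f$ is regular.

Let $X$ be uniformly distributed in $\Omega$ and independent of the vectors
introduced in Section~\ref{s: averages}. Denote by $\nu$ and $N$ the least
nonnegative integers such that
$$
\theta^\nu\leq\min\bigl(1,(p^2/n)^{1/3}\bigr)
\qquad\text{and}\qquad
\theta^N\leq\frac{1-\theta}{n(n+1)} .
$$
Then $\nu\leq N\leq C\log n$. Write $r=\theta^\nu$ and $r_0=\theta^N$. We treat
separately the scales below $r_0$, between $r_0$ and $r$, and above $r$.

Set $Z=X-r_0S$. Since $|r_0S|\leq1/n$, the point $Z$ lies in $L'=(1+1/n)L$, and
its conditional density given $S$ is at most $\e^{p+1}/|L'|$. So the law of
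$(Z,S)$ is at most $\e^{p+1}$ times the product of $\mu_{L'}$ and the law of $S$.
By \eqref{f: smooth JN} and \eqref{f: Jensen},
$$
\BE|f(X)-\cT_{r_0}f(Z)|=\BE|f(Z+r_0S)-\cT_{r_0}f(Z)|\leq Cp\log n .
$$
We pass from $X$ to $Z$ by subtracting the vectors $r_0\theta^kY_k$ one at a time.
At the $k$th step we apply Lemma~\ref{l: displacement}, with the isotropic body
$-K$, to the function $y\mapsto\BE\,\cT_{r_0}f(y-r_0\sum_{i<k}\theta^iY_i)$, whose
Lipschitz constant is at most $C/r_0$. Since $nr_0\leq1$, this gives
$|\BE\,\cT_{r_0}f(Z)-\BE\,\cT_{r_0}f(X)|\leq C\sum_k\theta^k\sqrt p$. Therefore
\begin{equation}\label{f: small}
|f_\Omega-\BE\,\cT_{r_0}f(X)|\leq Cp\log n .
\end{equation}

Next, $\cT_{\theta^k}f=\cA_{\theta^k}F$, where $F=\cT_{\theta^{k+1}}f$ and
$\Lip F\leq C\theta^{-k}$. By Lemma~\ref{l: displacement} with $s=\theta^k$,
\begin{equation}\label{f: middle}
|\BE\,\cT_{r_0}f(X)-\BE\,\cT_rf(X)|
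\leq C\sum_{k=\nu}^{N-1}\sqrt{p+n\theta^k}
\leq C\bigl(\sqrt p\,\log n+\sqrt{nr}\bigr).
\end{equation}

Finally, $\Lip\cT_rf\leq C/r$, so Proposition~\ref{p: I}~(ii) for the body $L$ and
\eqref{f: Jensen} give
\begin{equation}\label{f: large}
|\BE\,\cT_rf(X)-(\cT_rf)_L|\leq Cp/r .
\end{equation}
Estimates \eqref{f: small}--\eqref{f: large} also hold with $L$ in place of
$\Omega$, for the same $p$ and $r$. Hence
$$
|f_\Omega-f_L|\leq C\bigl(p\log n+\sqrt{nr}+p/r\bigr).
$$
The last two terms are at most $C(np)^{1/3}$ if $p^2\leq n$, and at most $p$
otherwise. This proves (i).

To prove (ii), let $\Omega$ be either of the sets $\{x\in B:\pm(f(x)-f_B)>t\}$.
If $|\Omega|>0$, apply (i) with $p=1+\log(|B|/|\Omega|)$. Since
$|f_\Omega-f_B|>t$, we get $p\geq c\min(t^3/n,t/\log n)$, as required.
\end{proof}

\begin{corollary}\label{c: JN}
There is an absolute constant $C$ such that:
\begin{enumerate}
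\item[(i)] $\|f\|_L\leq Cn^{1/3}\|f\|_K$ for all isotropic convex bodies $K$ and
$L$ in $\BR^n$;
\item[(ii)] $J(K)\leq Cn^{1/3}(\log n)^{-2/3}$ for every convex body $K$ in
$\BR^n$.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (i) follows by integrating \eqref{f: main} in $t$.

For (ii) we may assume that $K$ is isotropic. Suppose that $\|f\|_K\leq1$, and
regard $\xi=|f-f_K|$ as a random variable on $(K,\mu_K)$. Set
$T=C_1(n\log n)^{1/3}$ and $J=6T/\log n$, so that $\e^{T/J}=n^{1/6}$. By convexity
and the bound $\BE\xi\leq1$,
$$
\BE[\e^{\xi/J};\xi\leq T]\leq1+n^{1/6}/T .
$$
If $t\geq T$, then $t^3/n\geq6C_1^3\,t/J$ and $t/\log n\geq c\,C_1t/J$. Thus, given
$D\geq2$, for large $C_1$ inequality \eqref{f: main} yields
$\BP(\xi>t)\leq C\e^{-Dt/J}$ for all $t\geq T$. It follows that
$$
\BE[\e^{\xi/J};\xi>T]\leq2C\,n^{-(D-1)/6}.
$$
If first $D$ and then $C_1$ are chosen large enough, independently of $n$, the sum
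of the two bounds is at most $2$. By translation and dilation \eqref{f: J} holds.
\end{proof}

\section{Cubes, balls and polydiscs}\label{s: examples}

In this section we prove the lower bounds. A typical point of a cube has many
coordinates just below the level of a face, and none above it. We show that this
pattern is atypical in every Euclidean ball which is not very small, and that
polydiscs behave similarly with respect to their own homothets.

Suppose that $A\geq4$ and $0<\delta<1/(4A)$. For $d$ in $\BR$, to be thought of as
a depth below the boundary, define
$$
\varphi(d)=\mathbf 1_{[0,\delta]}(d)
\qquad\text{and}\qquad
\chi(d)=\mathbf 1_{(-\infty,0)}(d)
+\Bigl(\frac\delta{\max(d,A\delta)}\Bigr)^{3/2}+\frac\delta{\sqrt A}.
$$
The function $\chi$ is nonincreasing and bounded by $3$.

\begin{lemma}\label{l: layers}
There is a constant $C_0\geq1$, independent of $n$, $A$ and $\delta$, such that:
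\begin{enumerate}
\item[(i)] if $n\geq16$, $\xi$ is the first coordinate of a uniform point of
$\sqrt{n+2}\,\BB$, $r\geq A\delta$, $t\in\BR$ and $d=r(t-\xi)$, then
$\BE\varphi(d)\leq C_0\,\BE\chi(d)+C_0\,n^{-3/2}$;
\item[(ii)] if $z$ is a uniform point of a disc in $\BC$ whose radius $r$ lies in
$[A\delta,1-A\delta]\cup[1+\delta,\infty)$, and $d=1-|z|$, then
$\BE\varphi(d)\leq C_0\,\BE\chi(d)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We begin with (i). Set $\varepsilon=\delta/r$, so that $\varepsilon\leq1/4$ and
$\BE\varphi(d)=\BP(t-\varepsilon\leq\xi\leq t)$. If $t\leq0$, then
$\BE\chi(d)\geq1/2$, and there is nothing to prove.

Suppose that $0<t\leq\min(1/\varepsilon,\sqrt n/2)$. The density of $\xi$ is
proportional to $(1-x^2/(n+2))^{(n-1)/2}$. On $[t-\varepsilon,t+\varepsilon]$ its
logarithmic derivative is at most $2|x|$ in absolute value, so its logarithm varies
there by at most $5$. Hence
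$\BE\varphi(d)\leq\e^5\,\BP(\xi>t)\leq\e^5\,\BE\chi(d)$.

For the remaining $t$ we have $t>2$ and
$\BE\varphi(d)\leq\BP(\xi\geq t/2)\leq Ct^{-3}$. This suffices if $t>\sqrt n/2$.
If $t>1/\varepsilon$, then $A\delta\leq rt\leq\delta t^2$. Since $d\leq rt$ with
probability $1/2$, we get $\BE\chi(d)\geq\chi(rt)/2\geq t^{-3}/2$, and (i) follows.

We turn to (ii). Denote by $a$ the modulus of the centre of the disc, and set
$b=a+r$. By continuity we may assume that $a>0$. The circle $\{|z|=\rho\}$ meets the
disc in an arc of length $2\rho\,\alpha(\rho)$. By the law of cosines,
$1-\cos\alpha(\rho)$ is the truncation to $[0,2]$ of
$$
w(\rho)=\frac{(b-\rho)(\rho+r-a)}{2a\rho},
$$
so $\alpha(\rho)$ is comparable to the square root of this truncation.

Suppose that $b\geq1+\delta$. If $\rho\in[1-\delta,1]$, $\rho'\in[1,1+\delta/2]$ and
$w(\rho)>0$, then $b-\rho\leq4(b-\rho')$, whence $w(\rho)\leq8w(\rho')$ and
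$\alpha(\rho)\leq C\alpha(\rho')$. Integration in polar coordinates gives
$\BE\varphi(d)\leq C\,\BP(d<0)$.

If $b\leq1-\delta$, then $\BE\varphi(d)=0$. There remains the case $|b-1|<\delta$,
in which $A\delta\leq r\leq1-A\delta$ and $a\geq(1-r)/2$. For $1-\delta\leq\rho\leq b$
we have $b-\rho\leq2\delta$ and $\rho+r-a\leq2r$, so that
$$
\BE\varphi(d)\leq\frac{C\delta}{r^2}\Bigl(\frac{\delta r}{1-r}\Bigr)^{1/2}.
$$
If $r\geq1/2$, this is at most $C\delta/\sqrt A$. If $r<1/2$, it is at most
$C(\delta/r)^{3/2}$; moreover $d\leq2r+\delta\leq3r$ throughout the disc, so that
$\chi(d)\geq(\delta/(3r))^{3/2}$. In either case (ii) holds.
\end{proof}

From now on $A=(224\,C_0)^2$. Denote by $\BD$ the closed unit disc. We consider two
cases:
\begin{enumerate}
\item[(a)] $Q=[-1,1]^m$, $d_i(x)=1-x_i$, and $\cB$ is the family of Euclidean balls
of $\BR^m$;
\item[(b)] $Q=\BD^m$, $d_i(z)=1-|z_i|$, and $\cB=\cB_Q$.
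\end{enumerate}
In both we define
$$
\Phi=\sum_{i=1}^m\varphi(d_i),\qquad
\Psi=C_0\sum_{i=1}^m\chi(d_i)
\qquad\text{and}\qquad
h=\bigl(\sqrt\Phi-\sqrt\Psi\bigr)_+ .
$$

\begin{lemma}\label{l: h}
In both cases:
\begin{enumerate}
\item[(i)] $\mu_Q\bigl(h<\sqrt{m\delta}/4\bigr)\leq2\e^{-cm\delta}$;
\item[(ii)] for every $B$ in $\cB$, the distance in $L^2(\mu_B)$ between $h$ and
the constant $\bigl(\sqrt{\Phi_B}-\sqrt{\Psi_B}\bigr)_+$ is at most $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Under $\mu_Q$ the $d_i$ are independent and nonnegative, with density at most $2$.
Thus $\BE\chi(d_i)\leq7\delta/\sqrt A$, while $\BE\varphi(d_i)\geq\delta/2$. So
$\Phi_Q\geq m\delta/2$ and $\Psi_Q\leq m\delta/32$. By Bernstein's inequality,
$\Phi\geq m\delta/4$ and $\Psi\leq m\delta/16$ off a set of measure at most
$2\e^{-cm\delta}$. This gives (i).

To prove (ii), observe that under $\mu_B$
\begin{equation}\label{f: variance}
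\Var\sum_i\phi_i(d_i)\leq2\sum_i\Var\phi_i(d_i)
\end{equation}
for all bounded functions $\phi_i$. In case (b) the $d_i$ are independent. In case
(a) we use the inequality of E.~Carlen, E.~Lieb and M.~Loss \cite{CLL}: for a uniform
point $x$ of a Euclidean unit sphere and nonnegative functions $g_i$,
$\BE\prod_ig_i(x_i)\leq\prod_i(\BE g_i(x_i)^2)^{1/2}$. The same holds for a ball of
$\BR^m$, since its uniform measure is a coordinate projection of that on a sphere of
$\BR^{m+2}$. Take $g_i=1+\varepsilon(\phi_i(d_i)-\BE\phi_i(d_i))$ and compare the
terms of order $\varepsilon^2$; this gives \eqref{f: variance}.

The summands of $\Phi$ lie in $[0,1]$, so $\Var\Phi\leq2\Phi_B$. If $\Phi_B>0$, it
follows that $\BE(\sqrt\Phi-\sqrt{\Phi_B})^2\leq\Var\Phi/\Phi_B\leq2$, and the case
$\Phi_B=0$ is trivial. Likewise $\BE(\sqrt\Psi-\sqrt{\Psi_B})^2\leq6C_0$, and (ii)
follows.
\end{proof}

\begin{theorem}\label{t: examples}
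For all sufficiently large $n$:
\begin{enumerate}
\item[(i)] there is a function $f$ on $\BR^n$ with $\|f\|_\BB\leq C$ and
$\|f\|_{[-1,1]^n}\geq cn^{1/3}$;
\item[(ii)] if $n=4k+j$, where $0\leq j\leq3$, then
$J\bigl(\BD^{2k}\times[-1,1]^j\bigr)\geq cn^{1/3}(\log n)^{-5/6}$.
\end{enumerate}
\end{theorem}

\begin{proof}
To prove (i), consider case (a) with $m=n$ and $\delta=n^{-1/3}$, and set
$$
f(x)=\min\bigl(h(x),\,(x_1)_+/\delta\bigr).
$$
Let $B$ be a Euclidean ball of radius $r\sqrt{n+2}$. If $r\leq A\delta$, then
$x_1/\delta$ has variance at most $A^2$ on $B$, and $h$ has variance at most $C$ by
Lemma~\ref{l: h}~(ii). Hence $f$ has variance at most $C$ on $B$. If $r>A\delta$,
then $\Phi_B\leq\Psi_B+C_0$ by Lemma~\ref{l: layers}~(i), and
$(f^2)_B\leq(h^2)_B\leq C$ by Lemma~\ref{l: h}~(ii). Thus $\|f\|_\BB\leq C$.
On the other hand, $f$ vanishes on half of $Q$, and by Lemma~\ref{l: h}~(i) it is at
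least $n^{1/3}/4$ on a quarter of $Q$. Its mean oscillation on $Q$ is therefore at
least $n^{1/3}/16$.

In (ii) we may take $j=0$, by considering functions which do not depend on the last
$j$ variables. Consider case (b) with $m=2k$ and $\delta=(n^{-1}\log n)^{1/3}$. Denote
by $\lambda$ the first positive zero of the Bessel function $J_1$, and define
$$
g(z)=\frac1{\sqrt k}\sum_{i=1}^k
\cos(\lambda\operatorname{Re}z_{2i-1})\,\cos(\lambda\operatorname{Re}z_{2i}).
$$
Set $\gamma=2\sqrt{\log n}$ and
$$
f=\min\bigl(h,\,(g-\gamma-1)_+/\delta\bigr).
$$
We claim that $f$ has variance at most $C$ on every homothet $B=w+rQ$.

If $r\leq A\delta$, then $g$ has variance at most $Cr^2$ on $B$, because its summands
are independent and Lipschitz. The claim follows as in (i). If $r$ lies in
$[A\delta,1-A\delta]\cup[1+\delta,\infty)$, then $\Phi_B\leq\Psi_B$ by
Lemma~\ref{l: layers}~(ii), and $(f^2)_B\leq(h^2)_B\leq C$.

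Suppose finally that $|r-1|\leq A\delta$. The mean of
$\cos(\lambda\operatorname{Re}z_i)$ on $B$ is
$$
\cos(\lambda\operatorname{Re}w_i)\,\frac{2J_1(\lambda r)}{\lambda r},
$$
which is at most $C\delta$ in absolute value, whatever the centre $w$. Hence
$|g_B|\leq C\sqrt k\,\delta^2\leq1$ for large $n$. By Hoeffding's inequality,
$\mu_B(g>\gamma+1)\leq\e^{-\gamma^2/2}=n^{-2}$. Since $0\leq f\leq\sqrt n$, we obtain
$(f^2)_B\leq1/n$. This proves the claim, and also shows that $f_Q\leq1$.

On $Q$ the summands of $g$ are independent, identically distributed and bounded, with
mean zero and variance $\sigma^2>0$. Cram\'er's theorem \cite[Section~XVI.7]{Fe}
states that the ratio of $\mu_Q(g>\sigma s)$ to the standard Gaussian tail at $s$ tends
to $1$ if $s\to\infty$ and $s=o(k^{1/6})$. Thus $\mu_Q(g>2\gamma+1)\geq n^{-C}$.
Both $\gamma/\delta$ and $\sqrt{m\delta}$ are comparable to
$T=n^{1/3}(\log n)^{1/6}$. By Lemma~\ref{l: h}~(i),
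$$
\mu_Q(f-f_Q\geq cT)\geq n^{-C}-2\e^{-cm\delta}\geq n^{-C}/2 .
$$
Since $\|f\|_Q\leq C$, definition \eqref{f: J} forces
$\e^{cT/J(Q)}\leq4n^C$. Therefore $J(Q)\geq cT/\log n$, as required.
\end{proof}

Jensen's inequality shows that $J(K)\geq1$ for every $K$, so the restriction to large
$n$ affects only the constants. Theorem~\ref{t: examples} and Corollary~\ref{c: JN}
thus give \eqref{f: supJ} and the sharp comparison of cubes with balls.

\begin{remark}
The functions constructed above have bounded variance on all sets of $\cB$, and
\eqref{f: main} controls second moments. Hence both conclusions remain true when the
mean oscillation is replaced throughout by the quadratic oscillation used in
\cite{SZ}.
\end{remark}

\end{document}
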